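\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{example*}{Example}
\theoremstyle{remark}
\newtheorem*{remarks*}{Remarks}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sA}{\mathsf{A}}
\DeclareMathOperator{\PSL}{PSL}
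\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}

\begin{document}
\title{Gaussian values of modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We exhibit a sequence of compact Shimura curves on which almost all newforms, Maass or holomorphic, converge in law to a Gaussian field. This establishes the random wave conjecture in the level aspect for these families. The proof rests on a rigidity theorem for stationary processes on the infinite hypercube, which determines all moments from an inequality for the fourth.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a totally real number field and $B$ a quaternion division algebra over $F$ which is split at exactly one real place $v_0$. Put $G=B^\times/F^\times$. We give the compact space $[G]=G(F)\backslash G(\A_F)$ its invariant probability measure and write $R$ for right translation. For a finite place $v$, let $U_v\subset G(F_v)$ be the image of the unit group of a maximal order. An ideal $\fn$ prime to the discriminant of $B$ defines a Shimura curve $X_0(\fn)$. This is a compact arithmetic hyperbolic surface, possibly disconnected and with cone points.

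We fix throughout an \emph{archimedean type}: either Maass forms with Laplace eigenvalue in a compact interval $I\subset(\frac14,\infty)$ of positive length, or holomorphic forms of a given even weight $k\ge2$. A \emph{newform} of level $\fn$ is a newvector $f$ of this type in an infinite-dimensional automorphic representation $\pi$ of $G$ of conductor $\fn$. It is understood that $f$ is invariant under $G(F_v)$ at the real places $v\neq v_0$, and under $U_v$ at the finite places where $B$ ramifies. We normalize $\|f\|_2=1$ and take Maass forms to be real. Let $\cF(\fn)$ be the set of newforms of level $\fn$, one for each $\pi$.

\subsection{The random wave conjecture}
How are the values of $f$ distributed? Choosing $x\in[G]$ at random gives a random function $g\mapsto f(xg)$ on $\PSL_2(\R)\subset G(F_{v_0})$. Let $\cL_f$ be its law, and let $\cG_f$ be the law of the centered Gaussian field with the same covariance. For Maass forms $\cG_f$ is the monochromatic random wave on the hyperbolic plane. For holomorphic forms it is the hyperbolic Gaussian analytic function. Fix a metric for weak convergence of probability measures on $C(\PSL_2(\R),\mathbb C)$, and let
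\[
D(f):=\operatorname{dist}(\cL_f,\cG_f).
\]
The random wave conjecture predicts that $D(f)$ is small for newforms of large level. It goes back to Berry \cite{Be} and Hejhal--Rackner \cite{HR} in the eigenvalue aspect. For Laplace eigenfunctions the level aspect was formulated by Abert, Bergeron and Le~Masson \cite{ABL}.

The random model is also a source of expectations about sup-norms. Templier \cite{Te} showed that it can fail badly for extreme values: there are newforms of level $N=p^2$ on non-compact modular curves with $\|f\|_\infty\gg N^{1/4}$. These values occur on a vanishing proportion of the surface, and they leave the distribution of $f$ undetermined.

Evidence for the conjecture comes from low moments. In the eigenvalue aspect the third moment was treated by Watson \cite{Wa}. The fourth is known for Eisenstein series \cite{DK}, for dihedral forms \cite{HK} and, very recently, for Hecke--Maass forms on the modular surface \cite{Z}. In the level aspect there are upper bounds for the fourth moment \cite{Bl,Fi}. Gaussian limits have been proved on flat tori \cite{Bo}, on random regular graphs \cite{BS}, and for random superpositions of eigenfunctions \cite{ABL}. We know of no published example of a sequence of newforms with a Gaussian limit.

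\subsection{Main result}
We obtain such sequences over fields with many small primes. The letter $\fq$ denotes a prime ideal, of odd norm $q$, at which $B$ splits.

\begin{theorem}\label{th:main}
For every $\epsilon>0$ there is $n_0$, depending only on $\epsilon$ and the archimedean type, with the following property. If $F$ has at least $n_0$ prime ideals of norm at most $5$ at which $B$ splits, then
\[
\limsup_{q\to\infty}\ \frac{\#\{f\in\cF(\fq^2):D(f)>\epsilon\}}{\#\cF(\fq^2)}\le\epsilon .
\]
\end{theorem}

\begin{corollary}\label{cor:main}
There are connected compact Shimura curves $X_j=X_0(\fq_j^2)$ and subsets $\cF_j\subset\cF(\fq_j^2)$, of density tending to one, such that $\max_{f\in\cF_j}D(f)\to0$. In particular, uniformly in $f\in \cF_j$ and $t\ge0$,
\[
\frac{\area\{z\in X_j:|f(z)|>t\}}{\area(X_j)}\longrightarrow
\begin{cases}
\sqrt{2/\pi}\int_t^\infty e^{-s^2/2}\,ds&\text{for Maass forms},\\[2pt]
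e^{-t^2}&\text{for holomorphic forms}.
\end{cases}
\]
\end{corollary}

\begin{remarks*}
\begin{enumerate}[(i)]
\item Each $f$ is determined up to a scalar by its Hecke eigenvalues. There is no random superposition and no choice of basis.
\item For a fixed field we prove the conjecture only up to $\epsilon$. The exact limit requires the degree of $F$ to grow, and we obtain nothing over $\Q$. The convergence is in law, and no rate is claimed.
\item A single field suffices to show that most Maass newforms have a number of nodal domains proportional to the area, see Corollary~\ref{cor:nodal}.
\end{enumerate}
\end{remarks*}

\subsection{Quadratic twists}
In twist families there is no exceptional set. Let $v$ be a finite place where $B$ and $\pi$ are unramified. The matrix $\iota_v=\left(\begin{smallmatrix}0&1\\ \varpi_v&0\end{smallmatrix}\right)$ is an involution in $G(F_v)$, and
\[
\rho_v(f):=\langle R(\iota_v)f,f\rangle\in[-1,1]
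\]
is the eigenvalue on $f$ of the Hecke operator $T_v$, normalized so that $T_v1=1$. We call $v$ \emph{flexible} for $f$ if $0.72\le|\rho_v(f)|\le0.95$.

\begin{theorem}\label{th:twist}
For every $\epsilon>0$ there is $n_0$, depending only on $\epsilon$ and the archimedean type, with the following property. Let $f$ be a non-dihedral newform, of any level and for any $F$ and $B$, with at least $n_0$ flexible places. For a quadratic Hecke character $\chi$ of prime conductor, let $f_\chi$ be the newform of $\pi\otimes\chi$. Then $D(f_\chi)\le\epsilon$ for all but finitely many $\chi$.
\end{theorem}

\begin{example*}
The elliptic curve $y^2+y=x^3-x$ of conductor $37$ has $a_3=-3$. Let $F$ be a totally real cyclic field of large even degree in which $3$ splits completely. Let $B$ be ramified at one prime above $37$ and at all real places but one. Base change and the Jacquet--Langlands correspondence give a newform $f$ of weight two with $\rho_v(f)=-\frac34$ at every $v\mid3$. So all but finitely many of its quadratic twists of prime conductor are within $\epsilon$ of the Gaussian analytic function.
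\end{example*}

\subsection{Rigidity on the hypercube}
Both theorems rest on the following statement. Finite subsets of $\mathbb N$ are viewed as the vertices of the infinite hypercube.

\begin{theorem}\label{th:cube}
Let $\frac12<\rho^2<1$. Let $(X_S)$ be a real process indexed by the finite subsets of $\mathbb N$, with $\E X_SX_{S'}=r_{SS'}:=\rho^{|S\triangle S'|}$. Suppose that its law is invariant under the translations $S\mapsto S\triangle S_0$ and under the finitary permutations of $\mathbb N$. Suppose also that there is $C>0$ such that, for every finitely supported real matrix $c$,
\begin{equation}\label{V}\tag{V}
\E\Bigl(\sum_{S,S'} c_{SS'}(X_SX_{S'}-r_{SS'})\Bigr)^2\le C\sum_{S_1,S_2,S_3,S_4} c_{S_1S_2}c_{S_3S_4}r_{S_1S_3}r_{S_2S_4}.
\end{equation}
Then $(X_S)$ is a centered Gaussian process.
\end{theorem}

The threshold $\frac12$ is sharp (\S\ref{sec:sharp}). The symmetry assumption is the one considered in \cite[\S16]{Al}. The conclusion resembles the fourth moment theorem of Nualart--Peccati \cite{NP} and the characterization of Gaussian sequences by conditional moments \cite{BP}. Here, however, no Wiener chaos is given and the constant $C$ is arbitrary.

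\subsection{Ideas of proof}
Suppose that $v_1,\dots,v_n$ are flexible for $f$. The variables $f(x\prod_{i\in S}\iota_{v_i})$ form a stationary process on the $n$-dimensional cube. As $n\to\infty$ it yields a process with the symmetries of Theorem~\ref{th:cube}. Tempered eigenvalues at a place of norm $p$ satisfy $|\rho_v|\le2\sqrt p/(p+1)$, which exceeds $2^{-1/2}$ exactly when $p\le5$. This explains the hypothesis of Theorem~\ref{th:main}.

The level $\fq^2$ supplies \eqref{V}. On each orbit of $U_\fq$ the newform is a matrix coefficient of $\PGL_2(\F_q)$, and Deligne's theorem bounds the variance of products of such coefficients by an absolute constant (Section~\ref{sec:level}). The comparison of different test vectors is in the spirit of Bernstein--Reznikov \cite{BR}. What remains is equidistribution of mass on a fixed surface, which holds for almost all forms (Section~\ref{sec:pf}).

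To prove Theorem~\ref{th:cube} we consider the first non-Gaussian moment, of order $2m$ say, as a multilinear form. Positivity forces this form to be bounded. Symmetry then shows that one new coordinate multiplies its norm by at least $(\rho^2/(1-\rho^2))^{(m-1)/2}>1$. So the form is zero (Section~\ref{sec:cube}).

\section{Complements to the main results}

\subsection{Connected surfaces}
\begin{proof}[Proof of Corollary~\ref{cor:main}]
By the Chebotarev theorem there is a prime $p\equiv1\pmod{2^{j+1}}$ modulo which $3$ is a $2^j$-th power. The subfield $F_j\subset\Q(\zeta_p)$ of degree $2^j$ is totally real, and $3$ splits completely in it.

Let $L$ be the narrow Hilbert $2$-class field of $F_j$. It is a Galois $2$-extension of $\Q$ unramified outside $p$ and $\infty$. Its maximal abelian subfield lies in $\Q(\zeta_p)$ and is therefore cyclic, so $L/\Q$ itself is cyclic. Then $p$ is totally ramified in $L$, whence $L=F_j$.

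The narrow class number of $F_j$ is thus odd, and by strong approximation the curves $X_0(\fn)$ over $F_j$ are connected. Choose $B_j$ split above $3$. Apply Theorem~\ref{th:main} with $\epsilon=\epsilon_j$ tending slowly to zero, and take $\fq_j$ large enough.
\end{proof}

\subsection{Large values on compact surfaces}
Corollary~\ref{cor:main} gives
\[
\min_{f\in\cF_j}\|f\|_\infty\to\infty .
\]
Moreover every absolute moment of $f\in\cF_j$ is asymptotically at least its Gaussian value. The resonance method \cite{Mi} gives quantitative lower bounds, but only for sparse sets of forms, whereas here almost all forms are concerned. Whether polynomially large values occur on compact surfaces, as asked in \cite{Te}, is not decided by our results.

\subsection{Nodal domains}
The barrier argument of Nazarov--Sodin \cite{NS} now applies.

\begin{corollary}\label{cor:nodal}
Consider Maass forms with eigenvalue in $I$, and let $\epsilon>0$. There are $F$, $B$ and $c>0$ such that, for all large $q$, a proportion at least $1-\epsilon$ of the forms in $\cF(\fq^2)$ have at least $c\cdot\area(X_0(\fq^2))$ nodal domains.
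\end{corollary}

\begin{proof}
Let $\Phi_\lambda$ be the spherical function of eigenvalue $\lambda$ centered at a point $o$. Since $I\subset(\frac14,\infty)$ is compact, there is $r_0$ such that each $\Phi_\lambda$ with $\lambda\in I$ is negative on some circle about $o$ of radius at most $r_0$. Consider the open set $\mathcal O$ of functions whose real part is positive at $o$ and negative on some such circle.

The Gaussian wave is $\xi\Phi_\lambda+\phi$, with $\xi$ standard normal and independent of $\phi$. Taking $\xi$ large shows that $\mathcal O$ has positive probability. By compactness of $I$ there is $c'>0$ such that $\cL_f(\mathcal O)\ge c'$ whenever $D(f)$ is small enough. For such $f$, a proportion $c'$ of the surface is covered by nodal domains whose area is at most that of a disc of radius $r_0$. The claim follows from Theorem~\ref{th:main}.
\end{proof}

\subsection{The threshold}\label{sec:sharp}
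Theorem~\ref{th:cube} is false for $\rho=2^{-1/2}$. Put $u=(1,0)$ and $u'=2^{-1/2}(1,1)$. Let $e_S\in(\R^2)^{\otimes n}$ be the tensor with $u'$ in the slots belonging to $S$ and $u$ in the others. Let $\psi$ be uniform on the orbit of $e_\emptyset$ under the real Clifford group, and set $X_S=2^{n/2}\langle\psi,e_S\rangle$.

This group permutes the slots, and it exchanges $u$ and $u'$ in any one slot. Its orbits are spherical $7$-designs \cite{NRS}. Hence any limit in law as $n\to\infty$ has the required symmetries and satisfies \eqref{V}. But $X_\emptyset$ only takes the values $0$ and $\pm2^{j/2}$ with $j\ge0$.

\section{Proof of the rigidity theorem}\label{sec:cube}

\subsection{Reductions and notation}
Multiply $X$ by an independent random sign, and suppose that the resulting process is Gaussian, with law $\mu$. Then the law of $X$ has a translation-invariant density, bounded by $2$, with respect to $\mu$. The covariance tends to zero at infinity, so $\mu$ is mixing along the translations by $\{1,\dots,N\}$, and the density is constant.

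We may therefore assume that $X$ and $-X$ have the same law. Replacing $X_S$ by $(-1)^{|S|}X_S$ if necessary, we may also assume $\rho>0$. Put $\sigma=\sqrt{1-\rho^2}$, so that $\rho>\sigma$.

Let $u,w$ be an orthonormal basis of $\R^2$ and let $u'=\rho u+\sigma w$. Let $H$ be the union of the spaces $(\R^2)^{\otimes n}$ under the embeddings $y\mapsto y\otimes u$. The tensors $e_S$, with $u'$ in the slots belonging to $S$ and $u$ elsewhere, form a basis of $H$ with Gram matrix $(r_{SS'})$. So $e_S\mapsto X_S$ extends to a linear isometry $y\mapsto X(y)$ from $H$ to $L^2$.

An index $j$ is \emph{free} for $y\in H$ if $y$ is a combination of the $e_S$ with $j\notin S$. In that case $y[z]_j$ denotes the result of replacing $u$ by $z\in\R^2$ in slot $j$. For $Y\in H^{\otimes b}$ we define $Y[z]_j$ by doing so in every factor. The symmetries of $X$ have two consequences for a finite family of variables $X(y_i[z_i]_j)$.
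\begin{itemize}
\item Their joint law does not depend on the common free index $j$, which we often omit.
\item Their joint law is unchanged when the reflection exchanging $u$ and $u'$ is applied to all the $z_i$.
\end{itemize}

For $Y\in H^{\otimes b}$ let $W(Y)$ be its Wick polynomial in the variables $X(y)$. This is the polynomial with leading part $Y$ which would be orthogonal to all polynomials of lower degree if $X$ were Gaussian. It depends only on the symmetrization of $Y$. In this notation \eqref{V} says that
\begin{equation}\label{V2}
\E\,W(Y)^2\le C\|Y\|^2,\qquad Y\in H^{\otimes2}.
\end{equation}

\subsection{Existence of moments}
The next argument is due to Bryc \cite{Br}.

\begin{lemma}
All moments of $X$ are finite.
\end{lemma}

\begin{proof}
Let $U=X_\emptyset$ and $Z_j=X(e_\emptyset[w]_j)=(X_{\{j\}}-\rho U)/\sigma$. By \eqref{V2}, the averages $N^{-1}\sum_{j\le N}(Z_j^2-1)$ tend to zero in $L^2$. For bounded $h$ the number $\E(Z_j^2-1)h(U)$ does not depend on $j$, so it vanishes. With $U'=X_{\{1\}}$ we get
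\[
\E\bigl[(U'-\rho U)^2\bigm|U\bigr]=\sigma^2 .
\]
The same holds with $U$ and $U'$ exchanged.

Put $K=2/\sigma^2$ and suppose that $|U|\ge Kt$ and $|U'-\rho U|<t$. The identity $\sigma^2U=(U-\rho U')+\rho(U'-\rho U)$ gives $|U-\rho U'|\ge t$. Also $|U'|\ge(\rho K-1)t\ge t$, because $\rho>\sigma^2$. Hence the event $|U|\ge Kt$ is contained in
\[
\{|U|\ge t,\ |U'-\rho U|\ge t\}\cup\{|U'|\ge t,\ |U-\rho U'|\ge t\}.
\]
The conditional Chebyshev inequality gives $\mathbb P(|U|\ge Kt)\le2t^{-2}\,\mathbb P(|U|\ge t)$. By iteration the tail of $U$ decays faster than any power.
\end{proof}

\subsection{The first non-Gaussian moment}
Odd moments vanish. Let $m\ge2$ and assume that all joint moments of order less than $2m$ are Gaussian. Let $\kappa(y_1,\dots,y_{2m})$ be the difference between $\E X(y_1)\cdots X(y_{2m})$ and its Gaussian value. This is a symmetric multilinear form on $H$. It suffices to prove that $\kappa=0$, since Gaussian laws are determined by their moments.

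The expectation of a polynomial of degree at most $2m$ equals its Gaussian expectation plus $\kappa$ applied to its part of degree $2m$. In particular $\E W(Y)^2\ge0$ gives
\begin{equation}\label{pos}
\kappa(Y,Y)\ge-m!\,\|Y\|^2,\qquad Y\in H^{\otimes m}.
\end{equation}
For $1\le b\le m$ consider the property
\begin{equation}\label{Pb}\tag{$P_b$}
\kappa(y_1[w],\dots,y_b[w],y_{b+1},\dots,y_{2m})=0\quad\text{for all }y_1,\dots,y_{2m}\in H.
\end{equation}

\begin{lemma}\label{lem:Pb}
Suppose that, for every $Y\in H^{\otimes b}$, the average of $W(Y[w]_j)$ over $N$ free indices $j$ tends to zero in $L^2$ as $N\to\infty$. Then \eqref{Pb} holds. This is the case if $b<m$, and also if $b=m=2$.
\end{lemma}

\begin{proof}
Take $Y=y_1\otimes\dots\otimes y_b$. The left-hand side of \eqref{Pb} equals
\[
\E\Bigl[W(Y[w]_j)\prod_{i>b}X(y_i)\Bigr],
\]
because in the Gaussian model $W(Y[w]_j)$ is centered and independent of the product. This does not depend on $j$, and averaging over $j$ proves the first assertion.

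If $b<m$, the variables $W(Y[w]_j)$ are orthogonal and of equal norm, since only moments of order at most $2b<2m$ are involved. If $b=2$, apply \eqref{V2} to the sum of the orthogonal tensors $Y[w]_j$.
\end{proof}

Substitute $u'=\rho u+\sigma w$ and use $(P_1),\dots,(P_a)$. This gives, for $a<m$,
\begin{equation}\label{table}
\kappa(y_1[u'],\dots,y_a[u'],y_{a+1},\dots,y_{2m})=\rho^{\min(a,2m-a)}\,\kappa(y_1,\dots,y_{2m}).
\end{equation}
Exchanging $u$ and $u'$ shows that \eqref{table} also holds for $a>m$. It will hold for $a=m$ as soon as $(P_m)$ is known.

\begin{lemma}\label{lem:bounded}
The supremum $M$ of $|\kappa(y_1,\dots,y_{2m})|$ over unit vectors $y_i\in H$ is finite.
\end{lemma}

\begin{proof}
By polarization it suffices to bound $c=\kappa(y,\dots,y)$ for unit vectors $y$. By \eqref{pos} we have $c\ge-m!$. If $m=2$, the upper bound follows from \eqref{V2}.

Let $m\ge3$. Define a linear form $\ell$ on polynomials of degree at most $2m$ by
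\[
\ell(t^a)=\kappa\bigl(y[u']^{\otimes a}\otimes y^{\otimes(2m-a)}\bigr).
\]
For a small $\theta>0$ put $p(t)=\sum_ap_at^a=(t-\rho)-\theta t^{m-1}(t+\rho)$. Then
\[
p(t)^2=(t-\rho)^2-2\theta\,(t^{m+1}-\rho^2t^{m-1})+\theta^2t^{2m-2}(t+\rho)^2
\]
has no term in $t^m$. So \eqref{table} gives $\ell(p^2)=-\beta c$, where
\[
\beta=2\theta\rho^{m-1}\sigma^2-\theta^2(1+\rho^2)^2 .
\]
Fix $\theta$ so that $\beta>0$. The tensor $Y=\sum_ap_a\,y[u']^{\otimes a}\otimes y^{\otimes(m-a)}$ satisfies $\kappa(Y,Y)=\ell(p^2)$ and $\|Y\|\le\sum|p_a|$. By \eqref{pos}, $c\le m!\,\beta^{-1}(\sum|p_a|)^2$.
\end{proof}

\begin{lemma}\label{lem:middle}
Property $(P_m)$ holds.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:Pb} we may assume $m\ge3$. For $Y,Y'\in H^{\otimes m}$ and distinct free indices $i,j$, put
\[
\gamma(Y,Y')=\kappa(Y[w]_i,Y'[w]_j)=\E\,W(Y[w]_i)W(Y'[w]_j).
\]
This is a symmetric bilinear form which depends only on the symmetrizations of $Y$ and $Y'$. The number $\gamma(Y,Y)$ is the limit of the squared norms of the averages in Lemma~\ref{lem:Pb}. So $\gamma$ is positive semidefinite, and it suffices to prove that $\gamma=0$. Let
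\[
\Gamma=\sup_{\|y\|=1}\gamma(y^{\otimes m},y^{\otimes m}),
\]
so that $\Gamma\le M<\infty$.

Using a third free index, we see that $\gamma$ inherits from $\kappa$ the properties \eqref{Pb} for $b<m$ and \eqref{table} for $a\neq m$. Fix a unit vector $y$, and put $E_a=y[u']^{\otimes a}\otimes y^{\otimes(m-a)}$ and $c=\gamma(E_0,E_0)$. Then
\[
\gamma(E_a,E_b)=\rho^{\min(a+b,\,2m-a-b)}c\qquad(a+b\neq m).
\]
Since $m\ge3$, it follows that $\gamma(E_1-\rho E_0,E_1-\rho E_0)=0$. By Cauchy--Schwarz, $\gamma(E_1-\rho E_0,E_m)=0$, and therefore $\gamma(E_0,E_m)=\rho^{m-2}c$.

On the other hand, expanding $u'=\rho u+\sigma w$ gives
\[
\gamma(E_0,E_m)=\rho^mc+\sigma^m\gamma(y^{\otimes m},y[w]^{\otimes m}).
\]
Comparing the two expressions, and using Cauchy--Schwarz again,
\[
(\rho/\sigma)^{m-2}c=\gamma(y^{\otimes m},y[w]^{\otimes m})\le\Gamma .
\]
Taking the supremum over $y$ gives $(\rho/\sigma)^{m-2}\Gamma\le\Gamma$, so $\Gamma=0$. The tensors $y^{\otimes m}$ span the symmetric tensors, hence $\gamma=0$.
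\end{proof}

\subsection{Proof of Theorem~\ref{th:cube}}
Now \eqref{table} holds for every $a$. Let $y_1,\dots,y_{2m}$ be unit vectors, and write $c=\kappa(y_1,\dots,y_{2m})$. Substituting $w=(u'-\rho u)/\sigma$, we obtain
\begin{multline*}
\kappa(y_1[w],\dots,y_{m+1}[w],y_{m+2},\dots,y_{2m})\\
=\frac{c}{\sigma^{m+1}}\sum_{a=0}^{m+1}\binom{m+1}{a}(-\rho)^{m+1-a}\rho^{\min(a,2m-a)} .
\end{multline*}
The sum would vanish if the last factor were always $\rho^a$. The only term where it is not is $a=m+1$, so the sum equals $\rho^{m-1}-\rho^{m+1}=\rho^{m-1}\sigma^2$. The right-hand side is thus $(\rho/\sigma)^{m-1}c$, while the left-hand side is at most $M$ in absolute value.

Hence $(\rho/\sigma)^{m-1}M\le M$. Since $M$ is finite and $\rho>\sigma$, we conclude that $\kappa=0$. \qed

\section{Newvectors of level $\fq^2$}\label{sec:level}

\subsection{Products of spherical functions}
Let $\sG=\PGL_2(\F_q)$, let $\sA$ be its diagonal torus, and let $\eta$ be the quadratic character of $\F_q^\times$, with $\eta(0)=0$. In this section the implied constants are absolute.

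The irreducible representations of $\sG$ are $1$, $\eta\circ\det$, the Steinberg representation $\St$, and representations $\tau_\mu$ attached to non-trivial characters $\mu$ of $\T(\F_q)$. Here $\T$ is either $\mathbb G_m$ or the norm one torus of $\F_{q^2}$. The $\tau_\mu$ comprise the principal series and the cuspidal representations, for which $\mu^2\ne1$, and also $\St\otimes\eta$, to which we attach $(\T,\mu)=(\mathbb G_m,\eta)$. We have
\[
q-1\le\dim\tau_\mu\le q+1,\qquad\dim\tau_\mu^{\sA}=1,\qquad\dim\St^{\sA}=2 .
\]

\begin{lemma}\label{lem:finite}
Let $e$ be a unit vector in $\tau_\mu^{\sA}$, and let $\tau'$ be a non-trivial irreducible representation of $\sG$. The $\tau'$-isotypic component of $e\otimes e$ has squared norm $O(q^{-2}\dim\tau')$.
\end{lemma}

\begin{proof}
For an irreducible $\tau'$ let $\Psi_{\tau'}(g)$ be the average of its character over $g\sA$, so that $|\Psi_{\tau'}|\le\dim\tau'^{\sA}\le2$. For $\tau=\tau_\mu$ we have $\Psi_\tau(g)=\langle\tau(g)e,e\rangle$. All characters of $\sG$ are real, so the claim is that
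\begin{equation}\label{triple}
\frac1{|\sG|}\sum_{g\in\sG}\Psi_\tau(g)^2\,\Psi_{\tau'}(g)\ll q^{-2}.
\end{equation}
If $\tau'=\eta\circ\det$ then $\Psi_{\tau'}=0$, so we leave this case aside.

Put $s(g)=(\tr g)^2/\det g$, and $s(z)=z+z^{-1}+2$ for $z\in\T$. Let $\chi_\mu$ be the character of $\tau_\mu$. In the case of $\St\otimes\eta$ we add $\eta\circ\det$ to it, which does not change its averages over cosets of $\sA$. The character table gives $\chi_\mu(g)\ll1$ for $g\ne1$, and
\begin{equation}\label{char}
\chi_\mu(g)=\pm\sum_{\substack{z\in\T(\F_q)\\ s(z)=s(g)}}\mu(z)\qquad\text{if }s(g)\neq0,4.
\end{equation}
The sign depends only on $\T$.

\emph{Matrices with a zero entry.} There are $2(q-1)$ diagonal or antidiagonal elements, and they contribute $O(q^{-2})$ to \eqref{triple}. If $g$ is triangular but not diagonal, then $1\notin g\sA$ and the ratio of the diagonal entries runs over $\F_q^\times$ on $g\sA$. So \eqref{char} gives $\Psi_\tau(g)\ll q^{-1}$. The Weyl element sends $e$ to $\pm e$, so the same bound holds whenever exactly one entry of $g$ is zero. These $4(q-1)^2$ elements contribute $O(q^{-3})$.

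\emph{Generic matrices.} Let $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ with $abcd\neq0$, and put $x=ad/\det g$. Each $x\in\F_q\setminus\{0,1\}$ arises from $(q-1)^2$ elements of $\sG$.

Counting fixed points on $\mathbb P^1(\F_q)$ gives $\Psi_{\St}(g)=-2/(q-1)$. The mean of $\Psi_\tau^2$ is $1/\dim\tau$, so \eqref{triple} holds for $\tau'=\St$.

There remains $\tau'=\tau_{\mu'}$. We have $s(g\operatorname{diag}(t,1))=x\,s(at/d)$. This takes a given value $y$ for $1+\eta(y(y-4x))$ values of $t\in\F_q^\times$. Moreover $\eta(s(z))=\eta_\T(z)$ for $z\ne-1$, where $\eta_\T$ is the quadratic character of $\T(\F_q)$. Since $\mu\ne1$, \eqref{char} yields
\[
(q-1)\Psi_\tau(g)=\pm J_\mu(x)+O(1),\qquad J_\mu(x):=\sum_{z\in\T(\F_q)}(\mu\eta_\T)(z)\,\eta(s(z)-4x).
\]
Thus \eqref{triple} follows from the two estimates
\begin{equation}\label{deligne}
J_\mu(x)\ll q^{1/2},\qquad\sum_{x\ne0,1}J_\mu(x)^2J_{\mu'}(x)\ll q^2 .
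\end{equation}

The summand of $J_\mu(x)$ is the trace function of a tame rank one sheaf on a projective line minus four points. Its local monodromies there are $\mu,\mu^{-1},\eta,\eta$, and all are non-trivial. By Deligne \cite{De}, $-J_\mu$ is the trace function of a lisse sheaf $\cH_\mu$ on $\mathbb P^1\setminus\{0,1,\infty\}$, of rank two and pure of weight one. This gives the first estimate.

We claim that $\cH_\mu$ is tame and that its geometric monodromy group contains $\SL_2$. If $\mu=\eta$ and $\T=\mathbb G_m$, then $J_\mu(x)=\sum_y\eta(y(y-4)(y-4x))$. This is the Legendre family, for which the claim is classical.

Otherwise $\mu^2\neq1$. Then $s_*\cL_{\mu\eta_\T}$ is a tame, geometrically irreducible middle extension sheaf on the affine line, where $\cL_{\mu\eta_\T}$ is the rank one sheaf of the character $\mu\eta_\T$. Its local monodromy at each of $0$ and $4$ is a reflection of order two. Up to rescaling the variable, $\cH_\mu$ is its middle convolution with the Kummer sheaf of $\eta$. By Katz \cite[\S5.1 and Cor.~3.3.6]{Ka}, middle convolution preserves tameness and irreducibility for such sheaves, and it twists by $\eta$ the local monodromy modulo invariants at each finite point. So $\cH_\mu$ is irreducible and has a non-trivial unipotent local monodromy at $0$. This proves the claim.

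Consequently $\cH_\mu\otimes\cH_\mu$ is geometrically a sum of irreducible sheaves of ranks $1$ and $3$, whereas $\cH_{\mu'}$ is irreducible of rank $2$. The tensor product of the three sheaves therefore has $H^2_c=0$. It is tame of rank $8$, so $\dim H^1_c=8$. By \cite{De} the sum in \eqref{deligne} is at most $8q^2$ in absolute value.
\end{proof}

\subsection{The variance inequality}
From now on we replace a holomorphic newform $f$ by the real function $\sqrt2\operatorname{Re}f$. This is again a unit vector in $\pi$ which is the newvector at every finite place. Nothing is lost, because $\operatorname{Im}f$ is a translate of $\operatorname{Re}f$ by a rotation.

Let $f$ be a newform whose level is exactly divisible by $\fq^2$, and let $K(\fq)$ be the kernel of $U_\fq\to\sG$. Translating $f$ by a diagonal matrix at $\fq$ does not change $\cL_f$. After such a translation, the component of $f$ at $\fq$ spans the line fixed by the preimage of $\sA$ in $U_\fq$ \cite{Ca}. It thus generates an irreducible representation $\tau$ of $\sG$ with $\dim\tau^{\sA}=1$. Since $\pi_\fq$ is ramified, $\tau$ is one of the $\tau_\mu$.

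For $g,g'\in G(\A_F)$ with trivial component at $\fq$, define
\begin{align*}
Q_f(g,g';x)&=\int_{U_\fq}f(xkg)f(xkg')\,dk,\\
\delta_f(g,g')&=\bigl\|Q_f(g,g';\cdot)-\langle R(g)f,R(g')f\rangle\bigr\|_2 .
\end{align*}

\begin{proposition}\label{prop:var}
Let $g_1,\dots,g_N$ be such elements. Put $f_a=R(g_a)f$ and $r_{ab}=\langle f_a,f_b\rangle$, and suppose that $\delta_f(g_a,g_b)\le\delta\le1$ for all $a,b$. Then for every real matrix $c$,
\[
\Bigl\|\sum c_{ab}(f_af_b-r_{ab})\Bigr\|_2^2\le C\sum c_{ab}c_{a'b'}r_{aa'}r_{bb'}+O\Bigl(\delta\bigl(\textstyle\sum|c_{ab}|\bigr)^2\Bigr),
\]
where $C$ is an absolute constant.
\end{proposition}

\begin{proof}
Fix $x$ and let $d=\dim\tau$. There are vectors $\xi_a\in\tau$ such that $f_a(xk)=\sqrt d\,\langle\tau(k)e,\xi_a\rangle$ for $k\in U_\fq$. By Schur orthogonality their Gram matrix is $Q_{ab}(x):=Q_f(g_a,g_b;x)$. With $\Xi=\sum c_{ab}\,\xi_a\otimes\xi_b$ we have
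\[
\sum c_{ab}f_a(xk)f_b(xk)=d\,\langle(\tau\otimes\tau)(k)(e\otimes e),\Xi\rangle .
\]
The mean of this function of $k$ is $\sum c_{ab}Q_{ab}(x)$. Let $P_{\tau'}$ denote the isotypic projections. By Schur orthogonality and Lemma~\ref{lem:finite}, its variance is at most
\[
d^2\sum_{\tau'\neq1}\frac{\|P_{\tau'}(e\otimes e)\|^2\,\|P_{\tau'}\Xi\|^2}{\dim\tau'}\le C\|\Xi\|^2=C\sum c_{ab}c_{a'b'}Q_{aa'}(x)Q_{bb'}(x).
\]
Integrate over $x$ and use $\|Q_{ab}-r_{ab}\|_2\le\delta$.
\end{proof}

\subsection{A criterion}
Fix a dense sequence $\gamma_1,\gamma_2,\dots$ in $\PSL_2(\R)$. For a finite set $S$ of places put $\iota_S=\prod_{v\in S}\iota_v$.

\begin{proposition}\label{prop:crit}
For each $n$ let $f_n$ be a newform, for some $F_n$ and $B_n$, whose level is exactly divisible by $\fq_n^2$. Let $V_n$ be a set of $n$ flexible places for $f_n$. Suppose that $\delta_{f_n}(g,g')\le1/n$ for all $g,g'$ of the form $\gamma_a\iota_S$ with $a\le n$ and $S\subset V_n$. Then $D(f_n)\to0$.
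\end{proposition}

\begin{proof}
It suffices to find a subsequence of any given subsequence along which $D(f_n)\to0$. In the Maass case we may assume that the eigenvalues converge. By the pigeonhole principle we may shrink $V_n$, keeping $|V_n|\to\infty$, and assume that $\rho_v(f_n)\to\rho$ uniformly for $v\in V_n$. Then $\frac12<0.72^2\le\rho^2<1$.

The archimedean derivatives of $f_n$ of any given order are bounded in $L^2$. By the Sobolev inequality the laws $\cL_{f_n}$ and $\cG_{f_n}$ are tight. It is therefore enough to prove the following. For any fixed real $\alpha_1,\dots,\alpha_A$, the function $\phi_n=\sum_a\alpha_aR(\gamma_a)f_n$ converges in law to a centered normal variable of variance $\lim\|\phi_n\|_2^2$. This is clear if the variance is zero, so we may assume that it is one.

Let $v_1,v_2,\dots$ be a uniformly random enumeration of $V_n$, independent of the random point $x\in[G]$. Set
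\[
X^{(n)}_S=\phi_n\Bigl(x\prod_{i\in S}\iota_{v_i}\Bigr),\qquad S\subset\{1,\dots,|V_n|\}.
\]
The $\iota_v$ are commuting involutions and they preserve the measure on $[G]$. So this process is invariant under translations of the cube and under permutations of the coordinates. As $\phi_n$ is a pure tensor, for every enumeration we have
\[
\E_x\,X^{(n)}_SX^{(n)}_{S'}=\|\phi_n\|_2^2\prod_{i\in S\triangle S'}\rho_{v_i}(f_n)\longrightarrow\rho^{|S\triangle S'|}.
\]
Apply Proposition~\ref{prop:var} to the elements $\gamma_a\iota_S$. It shows that, for each fixed matrix $c$, the process $X^{(n)}$ satisfies \eqref{V} up to $o(1)$. In particular its fourth moments are bounded.

Any limit in law of the processes $X^{(n)}$ thus has covariance $\rho^{|S\triangle S'|}$, and it satisfies \eqref{V} by Fatou's lemma. By Theorem~\ref{th:cube} it is centered Gaussian. Since $X^{(n)}_\emptyset=\phi_n(x)$, the proof is complete.
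\end{proof}

\section{Proof of the main results}\label{sec:pf}

In \S\S\ref{sec:count}--\ref{sec:qe} the field and the algebra are fixed and $q\to\infty$. Implied constants may depend on everything except $\fq$, unless stated otherwise.

\subsection{Counting newforms}\label{sec:count}
For a finite place $v$ of norm $p$ at which $B$ splits, let $\nu_v$ be the spectral measure of the simple random walk on the $(p+1)$-regular tree. It has a positive density on the interval $|t|<2\sqrt p/(p+1)$, and no mass elsewhere.

We use the limit multiplicity theorem for the groups $K(\fq)$, see \cite{Sa,Sh}. Consider the representations $\pi$ of the given archimedean type which have $U_v$-fixed vectors at all finite $v\ne\fq$, counted with weight $\dim\pi_\fq^{K(\fq)}$. The theorem says that their total weight is $\asymp q^3$. It also says that, for any fixed finite set of split places, the tuple $(\rho_v)$ becomes equidistributed for $\prod\nu_v$.

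The weight is zero unless the conductor divides $\fq^2$, and it is $q+O(1)$ when the conductor is $\fq^2$. The forms of conductor dividing $\fq$ live on a cover of degree $q+1$ of a fixed surface, so they number $O(q)$ and have total weight $O(q^2)$. We deduce the following.

\begin{lemma}\label{lem:count}
We have $\#\cF(\fq^2)\asymp q^2$. For $f$ uniform in $\cF(\fq^2)$ and $v$ in a fixed finite set of split places, the $\rho_v(f)$ converge in law to independent variables with laws $\nu_v$.
\end{lemma}

\subsection{Equidistribution of mass}\label{sec:qe}
The next statement is a form of quantum ergodicity in the level aspect, compare \cite{LS,ABL}. We prove it by averaging over one Hecke operator, following an idea of \cite{BLL}.

\begin{proposition}\label{prop:qe}
Fix $g,g'\in G(\A_F)$, trivial at all but finitely many places. For $f$ uniform in $\cF(\fq^2)$, the quantity $\delta_f(g,g')$ tends to zero in probability.
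\end{proposition}

\begin{proof}
Write $Q_f=Q_f(g,g';\cdot)$. Let $\Sigma$ be a finite set of places containing the real places, those where $B$ ramifies, and those where $g$ or $g'$ is non-trivial. The functions $Q_f$ are invariant under a fixed compact open subgroup $U'$, which contains $U_v$ for all $v\notin\Sigma$. Their derivatives of any given order are bounded in $L^1$. By the Sobolev inequality they form a precompact subset of $L^2([G])^{U'}$. Their integrals are $\langle R(g)f,R(g')f\rangle$.

It therefore suffices to show that
\[
I_f:=\int_{[G]}aQ_f=\langle aR(g)f,R(g')f\rangle
\]
tends to zero in probability, for each fixed smooth $U'$-invariant vector $a$ in a non-trivial irreducible automorphic representation $\pi'$.

If $a=\chi\circ\nr$ for a quadratic character $\chi$, then $I_f=0$ unless $\pi\cong\pi\otimes\chi$. In that case $\rho_v(f)=0$ at a fixed unramified place with $\chi(v)=-1$. By Lemma~\ref{lem:count} this has probability $o(1)$.

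Now let $\pi'$ be infinite-dimensional. Fix a finite place $\ell\notin\Sigma$, and put
\[
G_*=\prod_{v\in\Sigma\cup\{\ell\}}G(F_v),\qquad Z=[G]\Big/K(\fq)\prod_{v\notin\Sigma\cup\{\ell,\fq\}}U_v .
\]
Give $Z$ the measure induced by a fixed Haar measure on $G_*$, so that $\vol(Z)\asymp q^3$.

For large $q$, no non-trivial element of a given compact subset of $G_*$ fixes a point of $Z$. Indeed $[G]$ is compact, so only finitely many elements of $G(F)$ can give rise to such a fixed point. Each of them, other than the identity, lies in $K(\fq)$ for only finitely many $\fq$. Hence for fixed $\psi_1,\psi_2\in C_c^\infty(G_*)$ and large $q$, the trace on $L^2(Z)$ is
\begin{equation}\label{trace}
\tr\bigl(R(\psi_2)\,a\,R(\psi_1)\,\bar a\bigr)=\vol(Z)\int_{G_*}\psi_2(u)\psi_1(u^{-1})\langle R(u)a,a\rangle\,du .
\end{equation}

Choose a smooth compactly supported function $\phi$ on $\prod_{v\in\Sigma}G(F_v)$ such that $R(\phi)f=c_ff$ with $c_f\ge1$ for all $f$ in our families. A multiple of a real, symmetric approximate identity will do, provided it is invariant under conjugation by rotations. For a real polynomial $h$ consider the operator
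\[
A_h=h(T_\ell)\,R(\phi)^*R(g')^*\,a\,R(g)R(\phi)\,h(T_\ell)
\]
on $L^2(Z)$, where $h(T_\ell)$ includes the projection on the $U_\ell$-fixed vectors.

This operator commutes with $U_\fq$. By Schur's lemma,
\[
\langle A_hf',f'\rangle=h(\rho_\ell(f))^2c_f^2I_f
\]
for every unit vector $f'$ in the copy of $\tau$ generated by $f$. These copies are orthogonal and have dimension at least $q-1$. So
\[
(q-1)\sum_{f\in\cF(\fq^2)}h(\rho_\ell(f))^4|I_f|^2\le\|A_h\|_{\mathrm{HS}}^2 .
\]

The right-hand side has the form \eqref{trace}. Each $\psi_i$ is the product of a fixed function at $\Sigma$ and of the radial kernel $k_h$ of $h(T_\ell)^2$ on the tree at $\ell$. Also $|\langle R(u)a,a\rangle|\le\omega(u_\ell)\|a\|_2^2$, where $\omega\le1$ is the absolute value of the spherical function of $\pi'_\ell$. This representation is infinite-dimensional, so $\omega$ tends to zero at infinity. The spectral theorem on the tree gives
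\[
\sum_zk_h(z)^2=\int h^4\,d\nu_\ell,\qquad |k_h(z)|\le\int h^2\,d\nu_\ell .
\]
Let $b_r$ be the number of vertices in the ball of radius $r$, and let $\omega_r$ be the supremum of $\omega$ outside it. We obtain
\[
\limsup_{q\to\infty}\ q^{-2}\sum_fh(\rho_\ell(f))^4|I_f|^2\ll b_r\Bigl(\int h^2d\nu_\ell\Bigr)^2+\omega_r\int h^4d\nu_\ell ,
\]
with a constant independent of $h$ and $r$. Since $|I_f|\le\|a\|_\infty$, this extends to all continuous $h$ on $[-1,1]$ by uniform approximation.

Let $h^4$ run through a partition of unity whose supports have $\nu_\ell$-measure at most $\theta$. Then $(\int h^2d\nu_\ell)^2\le\theta\int h^4d\nu_\ell$, and summing gives
\[
\limsup_{q\to\infty}q^{-2}\sum_f|I_f|^2\ll b_r\theta+\omega_r .
\]
Let $\theta\to0$ and then $r\to\infty$. By Lemma~\ref{lem:count}, $I_f\to0$ in probability.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}
Since $2\sqrt5/6>0.74$, the set $0.72\le|t|\le0.95$ has $\nu_v$-measure bounded below by an absolute constant at every split place of norm at most $5$.

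Suppose that the theorem fails for some $\epsilon$, and let $n\ge1$. Then there is a counterexample $(F_n,B_n)$ with as many such places as we wish. By Lemma~\ref{lem:count} and the law of large numbers, we may choose it so that for large $q$ the proportion of forms in $\cF(\fq^2)$ with fewer than $n$ flexible places of norm at most $5$ is below $\epsilon/2$. For infinitely many $\fq$, a proportion greater than $\epsilon$ have $D(f)>\epsilon$.

Apply Proposition~\ref{prop:qe} to the finitely many pairs of elements $\gamma_a\iota_S$, where $a\le n$ and $S$ is a set of split places of norm at most $5$. For a large enough $\fq_n$ we find a form $f_n$ with $D(f_n)>\epsilon$ which satisfies the hypotheses of Proposition~\ref{prop:crit}. As $n\to\infty$ this is a contradiction. \qed

\subsection{Proof of Theorem~\ref{th:twist}}
Fix a non-dihedral newform $f$, and fix $g,g'$ as in Proposition~\ref{prop:qe}. We first show that $\delta_{f_\chi}(g,g')\to0$ as the norm of the conductor $\fq$ of $\chi$ tends to infinity.

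For large $q$ the representation $\pi_\fq$ is unramified, and $\pi_\fq^{K(\fq)}\cong1\oplus\St$. The twist has conductor $\fq^2$ at $\fq$, and its representation $\tau$ is $\St\otimes\eta$. So $f_\chi=(\chi\circ\nr)\,h$, where $h\in\pi$ is a real unit vector which lies in $\St$ at $\fq$ and agrees with $f$ at the other places. Define $Q_h$ by the same formula as $Q_f$. Then $\delta_{f_\chi}(g,g')=\|Q_h-r\|_2$, with $r=\langle R(g)f,R(g')f\rangle$.

By Schur orthogonality $Q_h$ does not depend on the real unit vector $h\in\St$. Now $R(\iota_\fq)f$ is fixed by $K(\fq)$. With $\rho=\rho_\fq(f)$, it therefore equals $\rho f+\sqrt{1-\rho^2}\,h'$ for another such unit vector $h'$. Put $P=R(g)f\cdot R(g')f$. Averaging over $U_\fq$ gives
\[
T_\fq P=\rho^2P+(1-\rho^2)Q_h .
\]

Since $\pi$ is not dihedral, $P-r$ is orthogonal to all one-dimensional automorphic representations. By the Jacquet--Langlands correspondence and the Gelbart--Jacquet bound \cite{GJ}, the eigenvalues of $T_\fq$ on the infinite-dimensional ones are $O(q^{-1/4})$. Hence $\rho\to0$ and $T_\fq P\to r$ in $L^2$. It follows that $Q_h\to r$ in $L^2$, as required.

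Twisting preserves the archimedean type and the numbers $|\rho_v|$ for $v\neq\fq$. If the theorem failed, then for every $n$ there would be a non-dihedral newform with $n$ flexible places and infinitely many twists with $D(f_\chi)>\epsilon$. One of these twists would satisfy the hypotheses of Proposition~\ref{prop:crit}, and we would again reach a contradiction as $n\to\infty$. \qed

\end{document}
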